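\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}

\title[Wiener--Wintner on lattices and at the endpoint]{Polynomial Wiener--Wintner Theorems on Lattices and at the Endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove jump inequalities at the endpoint $r=2$, and $r$-variation bounds for all $r>2$, for ergodic averages and singular integrals with a supremum over all polynomial phases of bounded degree. They hold in $L^p$, $1<p<\infty$, for actions of finitely generated groups and of connected Lie groups of polynomial growth. A special case is the polynomial Carleson theorem on the integers. These results follow from one theorem on metric measure spaces, which has weaker hypotheses and a stronger conclusion than a theorem of Becker, Jamneshan, and Thiele.
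\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wiener--Wintner theorems}
Write $e(t)=e^{2\pi it}$. Lesigne \cite{Les} extended the ergodic theorem of Wiener and Wintner \cite{WW} from linear to polynomial phases.

\begin{theorem}\label{t:lesigne}
Let $U$ be a measure-preserving transformation of a probability space $(Y,\nu)$, and let $f\in L^1(Y)$. For almost every $\omega$, the averages
\begin{equation}\label{e:avgZ}
\frac1N\sum_{n=1}^N e(P(n))f(U^n\omega)
\end{equation}
converge for all real polynomials $P$ simultaneously.
\end{theorem}

We measure convergence in two ways. For a function $a$ on a subset of $\R$, the $r$-variation is
\[
\|a\|_{V^r}=\sup_{u_0<\dots<u_J}\Big(\sum_{i=1}^J|a(u_i)-a(u_{i-1})|^r\Big)^{1/r}.
\]
The jump count $N_\lambda(a)$ is the supremum of all $J$ for which there are $u_1<v_1\le\dots\le u_J<v_J$ with $|a(v_i)-a(u_i)|>\lambda$ for every $i$.

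Becker, Jamneshan, and Thiele \cite{BJT} proved $r$-variation bounds, for $r>2$ and uniformly in the phase, for actions of homogeneous Lie groups. They left open the case of lattices, including the setting of Theorem \ref{t:lesigne}. We settle that case, and also reach the endpoint $r=2$.

\begin{theorem}\label{t:Z}
Let $1<p<\infty$ and $d\ge1$. Let $U$ be an invertible measure-preserving transformation of a $\sigma$-finite space $(Y,\nu)$, and let $f\in L^p(Y)$. Let $T_N(P,f)(\omega)$ denote either \eqref{e:avgZ} or
\begin{equation}\label{e:hilbZ}
\sum_{0<|n|\le N}\frac{e(P(n))}{n}f(U^n\omega).
\end{equation}
Then for all $\lambda>0$ and $2<r<\infty$, with jumps and variation taken in $N$,
\begin{align*}
\Big\|\sup_{\deg P\le d}\lambda N_\lambda(T_N(P,f))^{1/2}\Big\|_p&\le C_{p,d}\|f\|_p,\\
\Big\|\sup_{\deg P\le d}\|T_N(P,f)\|_{V^r}\Big\|_p&\le C_{p,d}\frac r{r-2}\|f\|_p.
\end{align*}
In particular, for almost every $\omega$, both \eqref{e:avgZ} and \eqref{e:hilbZ} converge for all real polynomials $P$.
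\end{theorem}

Taking for $U$ the shift on $\Z$ gives the discrete polynomial Carleson theorem. Its quadratic case is posed as an open problem in \cite{KR,BJT}.

\begin{cor}\label{c:carleson}
For $1<p<\infty$ and $d\ge1$,
\[
\Big\|\sup_{\deg P\le d}\ \sup_{N\ge1}\Big|\sum_{0<|n|\le N}f(x-n)\frac{e(P(n))}n\Big|\Big\|_{\ell^p(\Z)}\le C_{p,d}\|f\|_{\ell^p(\Z)}.
\]
\end{cor}

\subsection{Main result on metric measure spaces}\label{ss:setup}
The following setup covers discrete and continuous spaces together. We fix $\alpha,\eta\in(0,1]$. Balls are open and come with a center and a radius.

\subsubsection{Metric measure space}
Let $(X,\rho)$ be a complete metric space with a Borel measure $\mu$ such that $\mu(B(x,R))=V(R)\in(0,\infty)$ does not depend on $x$. Put $h_0=\inf_{x\ne y}\rho(x,y)$. We assume for all $R>0$ that
\begin{equation}\label{e:vol}
\begin{aligned}
V(2R)&\le CV(R),\\
V(R+h)-V(R)&\le C(h/R)^\eta\,V(R)\qquad(h_0\le h\le R).
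\end{aligned}
\end{equation}

\subsubsection{Modulation functions}
Let $B$ be a ball of radius $R$. A \emph{bump} on $B$ is a function $\varphi\colon X\to[0,1]$ that vanishes outside $B$ and has Lipschitz constant at most $1/R$. We write
\[
[g]_B=R^\eta\sup_{y,y'\in B,\ y\ne y'}\frac{|g(y)-g(y')|}{\rho(y,y')^\eta}.
\]
A collection $\cQ$ of Borel functions $X\to\R/\Z$ is \emph{admissible} if there is $C_*\ge1$ with the following property. For every $Q\in\cQ$ and $0<\delta\le1/2$ there is a list $\cL(Q,\delta)\subset\cQ$ of at most $\delta^{-C_*}$ functions such that, whenever $P\in\cQ$ and $\varphi$ is a bump on a ball $B$,
\begin{equation}\label{e:adm}
\Big|\int e(P-Q)\varphi\dd\mu\Big|\ge\delta\mu(B)
\quad\Longrightarrow\quad
\min_{L\in\cL(Q,\delta)}[e(P-L)]_B\le\delta^{-C_*}.
\end{equation}
The list may not depend on $B$. For polynomials on $\R$ it is $\{Q\}$. On $\Z$ it consists of the sums of $Q$ and a rational polynomial with small denominator.

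\subsubsection{Singular integral kernels}
A \emph{cancellative $\alpha$-kernel} is a measurable function $K\colon X\times X\to\mathbb C$ with three properties. First, $|K(x,y)|\le1/V(\rho(x,y))$ for $x\ne y$. Second,
\[
|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\le\Big(\frac{\rho(y,y')}{\rho(x,y)}\Big)^\alpha\frac1{V(\rho(x,y))}
\]
for $0<2\rho(y,y')\le\rho(x,y)$. Third, $K(x,\cdot)$ and $K(\cdot,x)$ have integral zero on $B(x,R_2)\setminus B(x,R_1)$ for all $0<R_1<R_2$.

\subsubsection{Statement of the main result}
Given such a kernel, set
\begin{align*}
A_Rg(x)&=\frac1{V(R)}\int_{B(x,R)}g\dd\mu,\\
S_Rg(x)&=\int(\one_{B(x,R)}-\one_{B(x,1)})(y)K(x,y)g(y)\dd\mu(y).
\end{align*}
Only increments in $R$ will matter, so the radius $1$ plays no role. From now on $T$ stands for $A$ or $S$, and $T_R(Q,f)=T_R(e(Q)f)$. Constants $C,c>0$ depend only on $\alpha,\eta,C_*$ and the constant in \eqref{e:vol}, unless a subscript says otherwise.

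\begin{theorem}\label{t:metric}
Let $\cQ$ be admissible and $1<p<\infty$. For all $f\in L^p(X)$, $\lambda>0$ and $2<r<\infty$, with jumps and variation taken in $R\in(0,\infty)$,
\begin{align}
\Big\|\sup_{Q\in\cQ}\lambda N_\lambda(T_R(Q,f))^{1/2}\Big\|_p&\le C_p\|f\|_p,\label{e:jump}\\
\Big\|\sup_{Q\in\cQ}\|T_R(Q,f)\|_{V^r}\Big\|_p&\le C_p\frac r{r-2}\|f\|_p.\label{e:var}
\end{align}
If $|f|\le\one_F$, then also
\begin{equation}\label{e:hunt}
\mu\Big\{\sup_{Q\in\cQ}\lambda N_\lambda(T_R(Q,f))^{1/2}>\tau\Big\}\le C\mu(F)
\begin{cases}\tau^{-1}\log(2/\tau),&0<\tau\le1,\\ \exp(-c\tau),&\tau>1.\end{cases}
\end{equation}
\end{theorem}

The main result of \cite{BJT}, Theorem 1.3 there, is \eqref{e:var} with an unspecified dependence on $r$, for $V(R)=CR^D$ and for compatible cancellative collections. By Lemma \ref{l:BJT}, those collections are admissible with one-element lists. So Theorem \ref{t:metric} contains that result. To our knowledge, \eqref{e:jump} and \eqref{e:hunt} are new even for polynomials on $\R$.

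\subsection{Groups of polynomial growth}\label{ss:groups}
For a function $Q$ from a group $G$ to an abelian group, let $\Delta_hQ(x)=Q(hx)-Q(x)$. We call $Q$ a (Leibman) polynomial of degree at most $d$ if $\Delta_{h_0}\cdots\Delta_{h_d}Q=0$ for all $h_0,\dots,h_d\in G$. We consider three cases. In each, $\mu$ is Haar measure, $\rho$ is right-invariant, and $o$ is the identity.
\begin{itemize}
\item[(D)] $G$ is finitely generated and of polynomial growth, $\rho$ is the word metric of a finite symmetric generating set $\Sigma$, and $\cQ$ consists of all polynomials $G\to\R/\Z$ of degree at most $d$.
\item[(L)] $G$ is a connected Lie group of polynomial growth, $\rho$ is the Carnot--Carath\'eodory metric of a finite set $\Sigma$ generating the Lie algebra, and $\cQ$ consists of all continuous polynomials $G\to\R$ of degree at most $d$.
\item[(H)] $G$ is a homogeneous Lie group with the metric used in \cite{BJT}, and $\cQ$ is as in (L).
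\end{itemize}
Case (D) includes all lattices in connected nilpotent Lie groups. Case (L) includes all connected nilpotent Lie groups, homogeneous or not, with a right-invariant Riemannian metric.

\begin{cor}\label{c:groups}
The conclusions of Theorem \ref{t:metric} hold in cases \textup{(D)}, \textup{(L)}, \textup{(H)}.
\end{cor}

Let $U$ be a measurable, measure-preserving action of $G$ on a $\sigma$-finite space $(Y,\nu)$. Let $k$ be a function on $G$ such that $K(x,y)=k(yx^{-1})$ is a cancellative $\alpha$-kernel. Define
\begin{align*}
A^U_R(Q,f)(\omega)&=\frac1{V(R)}\int_{B(o,R)}e(Q(g))f(U^g\omega)\dd\mu(g),\\
S^U_R(Q,f)(\omega)&=\int(\one_{B(o,R)}-\one_{B(o,1)})(g)\,k(g)e(Q(g))f(U^g\omega)\dd\mu(g).
\end{align*}

\begin{theorem}\label{t:ergodic}
In cases \textup{(D)}, \textup{(L)}, \textup{(H)}, the estimates \eqref{e:jump} and \eqref{e:var} hold for $A^U_R$ and $S^U_R$ on $L^p(Y)$, $1<p<\infty$, with constants independent of the action.
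\end{theorem}

\subsection{Remarks}

\subsubsection{Variation and jump estimates}
For linear phases, quantitative Wiener--Wintner theorems are due to Lacey and Terwilleger \cite{LT} and to Oberlin, Seeger, Tao, Thiele, and Wright \cite{OSTTW}. The polynomial result of \cite{BJT} rests on the Carleson theorem of \cite{BDJST}, which extends those of Lie \cite{Lie} and Zorin-Kranich \cite{ZKpoly}. The $2$-variation is unbounded already without modulation, and jump inequalities are the standard substitute. For the unmodulated theory see \cite{PX,Bou,JSW}, and see \cite{ZKvar,HL} for doubling spaces and groups of polynomial growth.

\subsubsection{Lattices}
Discrete Carleson operators with nonlinear phases were bounded by Krause and Roos \cite{KR} for monomials, and by Krause \cite{KrSW} for all polynomials without a linear term. For the latter class on $\Z$, Krause \cite{KrWW} proved variation bounds for smooth averages along lacunary times, in the range $r>\max(p,p')$. These operators have no modulation invariance. Theorem \ref{t:Z} allows linear and higher order terms together, with sharp cutoffs, all times, and all $r>2$.

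\subsubsection{Range of exponents}
The restriction $p>1$ is necessary even for averages with linear phases on $\Z$, as an example of Kolmogorov type shows. Let $N=100^m$ and $L=100^{N+1}$, and let $f$ be the indicator function of the points $y_j=jL+100^j$, $1\le j\le N$. For $\epsilon_j\in\{0,1\}$, the frequency $\theta=\frac12\sum_j\epsilon_j100^{-j}$ satisfies $|e(\theta y_j)-(-1)^{\epsilon_j}|<1/25$ for all $j$. Given $x\in[NL/3,2NL/3]$, put $R_i=100^iL$ and prescribe the sign $(-1)^i$ where $R_{i-1}\le|y_j-x|<R_i$. For $1\le i<m$, the modulated average over $B(x,R_i)$ is then within $1/(2L)$ of $(-1)^i/L$. So the maximal $r$-variation is at least $(m-2)^{1/r}/L$ at about $NL/3$ points, while $\|f\|_1=N$. Weak type $(1,1)$ therefore fails for every $r<\infty$.

\subsubsection{The method}
We use no Carleson theorem as an input. The scheme of the proof goes back to Carleson \cite{Car} and Hunt \cite{Hunt}: select large local coefficients, discard exceptional sets using exponential integrability, and estimate pointwise elsewhere. The form of \eqref{e:hunt} is also Hunt's. Demeter \cite[Section 4]{Dem} explains this scheme in the Walsh model. Recently Di Plinio \cite{DP} carried it out for linear phases and UMD-valued functions, using only a polynomial packing bound for single tiles. Our selection algorithm is matching pursuit \cite{MZ}.

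Our contribution is to show that the whole scheme runs on \eqref{e:adm} alone. Matching pursuit needs no orthogonality between phases, and lists of polynomial length cost only a logarithm. This is how rational resonances are absorbed.

\subsubsection{Generality of the kernels}
Like \cite{BJT}, we assume exact cancellation on annuli and smoothness in both variables. We do not recover the maximal estimates of \cite{BDJST,KrSW} for the wider classes of kernels treated there.

\subsection{Structure of the paper}
Section \ref{s:red} reduces Theorem \ref{t:metric} to a distributional inequality, Proposition \ref{p:main}. Section \ref{s:unmod} contains the estimates without modulation, and Section \ref{s:main} proves the proposition. In Section \ref{s:groups} we verify the hypotheses in the examples. The ergodic statements are deduced in Appendix \ref{s:transfer}.

\section{Reduction to a distributional inequality}\label{s:red}

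\subsection{A family of seminorms}
For an integer $J\ge1$ define
\[
\|a\|_{[J]}=J^{-1/2}\sup_{u_1\le v_1\le\dots\le u_J\le v_J}\sum_{i=1}^J|a(v_i)-a(u_i)|.
\]
This is a form of the $K$-functional used for jumps in \cite{PX,MSZ}. Clearly $\|a\|_{[J]}\le\|a\|_{V^2}$, and
\begin{equation}\label{e:Jjump}
N_\lambda(a)\ge J\quad\Longrightarrow\quad\|a\|_{[J]}\ge\lambda J^{1/2}.
\end{equation}
Along any partition, the $J$-th largest increment of $a$ is at most $J^{-1/2}\|a\|_{[J]}$. Grouping the increments with rank in $[2^i,2^{i+1})$ gives
\begin{equation}\label{e:Jvar}
\|a\|_{V^r}\le\sum_{i\ge0}2^{-i(1/2-1/r)}\|a\|_{[2^i]}.
\end{equation}

For integers $l\le s$, let $\cV_{l,s}g(x)$ be the seminorm $\|\cdot\|_{[J]}$ of $u\mapsto T_ug(x)$ on $[2^l,2^{s+1}]$. It is sublinear in $g$, increases with the interval $[l,s]$, and depends only on the restriction of $g$ to $B(x,2^{s+1})$. For $l\le k<s$ we have
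\begin{equation}\label{e:split}
\cV_{l,s}g\le\cV_{l,k}g+\cV_{k+1,s}g.
\end{equation}
Set
\[
\cC_Jf=\sup_{Q\in\cQ}\sup_{l\le s}\cV_{l,s}(e(Q)f).
\]
All our suprema are measurable. Indeed, $T_ug(x)$ is left-continuous in $u$, and $\{e(Q):Q\in\cQ\}$ is separable in $L^1_{\mathrm{loc}}$, so countably many $u$ and $Q$ suffice.

\subsection{Main proposition}
Let $M$ be the centered Hardy--Littlewood maximal operator. No constant below depends on $J$.

\begin{prop}\label{p:main}
Let $f\in L^2(X)$ with $|f|\le1$, and let $n_0\ge0$ and $t\ge1$ be integers. Then
\[
\mu\big\{\cC_Jf>C(n_0+t)2^{-n_0},\ Mf\le2^{-n_0}\big\}\le C2^{-t}\|f\|_2^2.
\]
\end{prop}

\subsection{Proof of Theorem \ref{t:metric}}\label{ss:deduce}
Let $|f|\le\one_F$ with $\mu(F)<\infty$, and let $C$ be the constant of the proposition. For $\tau\ge C$, take $n_0=0$ and $t=\lfloor\tau/C\rfloor$. For $\tau<C$, take $t=1$ and the least $n_0$ with $C(n_0+1)2^{-n_0}\le\tau$, and estimate $\mu\{Mf>2^{-n_0}\}$ by the weak type $(1,1)$ of $M$. This bounds $\mu\{\cC_Jf>\tau\}$ by the right-hand side of \eqref{e:hunt}.

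Thus the sublinear operator $\cC_J$ has restricted weak type $(p,p)$ for all $1<p<\infty$. Marcinkiewicz interpolation and Fatou's lemma give
\begin{equation}\label{e:CJ}
\|\cC_Jf\|_p\le C_p\|f\|_p\qquad(1<p<\infty).
\end{equation}
Now \eqref{e:var} follows from \eqref{e:Jvar}.

By \eqref{e:Jjump}, the set on the left of \eqref{e:hunt} is contained in $\{\cC_Jf>\tau\}$ for $J=\lfloor\tau^2/\lambda^2\rfloor+1$. This proves \eqref{e:hunt}. For general $f\in L^p$, choose $1<p_0<p<p_1<\infty$ and split $f$ at height $\tau$. By \eqref{e:CJ}, the same set has measure at most
\[
C_p\tau^{-p_0}\int_{|f|>\tau}|f|^{p_0}\dd\mu+C_p\tau^{-p_1}\int_{|f|\le\tau}|f|^{p_1}\dd\mu.
\]
Integration against $p\tau^{p-1}\dd\tau$ gives \eqref{e:jump}. \qed

\section{Estimates without modulation}\label{s:unmod}

The goal of this section is Lemma \ref{l:flat}. The lemmas before it adapt standard arguments, see \cite{JSW,ZKvar}. We include their proofs to cover spaces with atoms.

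\subsection{Dyadic cubes}
We use Christ's cubes \cite[Theorem 11]{Chr}, with generations repeated so that the scales are powers of two. For each $j\in\Z$ there is a family of disjoint open sets, the cubes of scale $j$, covering $X$ up to a null set. We ignore these null sets. Each cube $I$ of scale $s(I)=j$ lies in a unique cube of scale $j+1$, has diameter at most $2^j$, and contains a ball $B(z_I,c2^j)$. For some $\kappa>0$ and all $\theta>0$,
\begin{equation}\label{e:bdry}
\mu\{y\in I:\rho(y,X\setminus I)\le\theta2^j\}\le C\theta^\kappa\mu(I).
\end{equation}
A cube remembers its scale, and the relation $I'\subset I$ between cubes includes $s(I')\le s(I)$.

Let $\E_Ig$ be the average of $g$ over $I$, and let $\E_j$ be the conditional expectation onto the cubes of scale $j$. Let $M_kg(x)$ be the average of $g$ over
\[
B_k(x)=B(x,2^{k+3}).
\]
Since $V$ does not depend on the center, $M_k$ is self-adjoint and contracts every $L^p$.

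\subsection{A single scale}
Let $v_kg(x)$ be the $2$-variation of $u\mapsto T_ug(x)$ on $[2^k,2^{k+1}]$, so that $\cV_{k,k}g\le v_kg$. Put
\[
\overline T_k=2^{-k}\int_{2^k}^{2^{k+1}}T_u\dd u,\qquad D_k=\overline T_{k+1}-\overline T_k.
\]
We have $|T_ug-\overline T_kg|\le v_kg$ on $[2^k,2^{k+1}]$. Separating increments within one dyadic block from increments across blocks, we obtain
\begin{equation}\label{e:longshort}
\cV_{l,s}g\le\big\|(\overline T_kg)_{l\le k\le s}\big\|_{[J]}+C\Big(\sum_{k=l}^s(v_kg)^2\Big)^{1/2}.
\end{equation}
Fix $\gamma=\min(\alpha/2,\eta/4,\kappa/2)$.

\begin{lemma}\label{l:single}
Let $j\le k$.
\begin{itemize}
\item[(a)] We have $v_kg+|D_kg|+|D_k^*g|\le CM_k|g|$. The left-hand side vanishes at $x$ if $g$ is constant on $B_k(x)$.
\item[(b)] If $\E_jg=0$, then
\begin{align*}
|D_kg|+|D_k^*g|&\le C2^{-\gamma(k-j)}M_k\E_j|g|,\\
v_kg&\le C2^{-\gamma(k-j)}\big(M_k[(\E_j|g|)^2]\big)^{1/2}.
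\end{align*}
\item[(c)] If $|g|\le1$ and $\rho(x,x')\le2^j$, then the $2$-variation of $u\mapsto T_ug(x)-T_ug(x')$ on $[2^k,2^{k+1}]$ is at most $C2^{-\gamma(k-j)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_u$ be the kernel of $T_u$, and let $K_{u,v}=K_v-K_u$ for $u,v\in[2^k,2^{k+2}]$. The kernel estimates below also hold with the two variables exchanged. We have
\begin{equation}\label{e:V1}
\|K_u(x,y)\|_{V^1(u\in[2^k,2^{k+2}])}\le\frac C{V(2^k)}\one_{\rho(x,y)<2^{k+2}},
\end{equation}
and $K_{u,v}(x,\cdot)$ has integral zero. This gives (a).

If $2^j<h_0$, then $g=0$ in (b) and $x=x'$ in (c). So assume $2^j\ge h_0$. By \eqref{e:vol}, the shell $Z_u=\{y:|\rho(x,y)-u|\le2^j\}\subset B_k(x)$ satisfies
\begin{equation}\label{e:shell}
\mu(Z_u)\le C2^{-\eta(k-j)}V(2^k).
\end{equation}
For $\rho(y,y')\le2^j$ we have
\begin{equation}\label{e:reg}
|K_{u,v}(x,y)-K_{u,v}(x,y')|\le\frac C{V(2^k)}\big(2^{-\alpha(k-j)}\one_{B_k(x)}+\one_{Z_u\cup Z_v}\big)(y).
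\end{equation}
For $j=k$ this follows from \eqref{e:V1}. For $j<k$ and $y\notin Z_u\cup Z_v$, the cutoffs agree at $y$ and $y'$, and the smoothness of $K$ applies.

Suppose $\E_jg=0$. On each cube of scale $j$, subtract from $K_{u,v}(x,\cdot)$ its average. Then \eqref{e:reg} gives
\begin{equation}\label{e:incr}
|T_vg-T_ug|(x)\le C2^{-\alpha(k-j)}M_k\E_j|g|(x)+\frac C{V(2^k)}\int_{Z_u\cup Z_v}\E_j|g|\dd\mu.
\end{equation}
A given point lies in $Z_u$ only for $u$ in an interval of length $2^{j+1}$. Averaging \eqref{e:incr} in $u$ and $v$ thus proves (b) for $D_k$, and the same argument applies to $D_k^*$.

By Cauchy--Schwarz and \eqref{e:shell}, the right-hand side of \eqref{e:incr} is at most $C2^{-2\gamma(k-j)}(M_k[(\E_j|g|)^2](x))^{1/2}$. By \eqref{e:V1}, the $1$-variation of $T_ug(x)$ is at most $CM_k\E_j|g|(x)$. The bound for $v_k$ now follows from
\[
\|a\|_{V^2}^2\le\|a\|_{V^1}\sup_{u,v}|a(v)-a(u)|.
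\]

In (c), the $1$-variation is at most $C$. Each increment is at most $C2^{-2\gamma(k-j)}$, by \eqref{e:shell} and the transposed form of \eqref{e:reg}. We conclude in the same way.
\end{proof}

\subsection{Weak type and exponential integrability}

\begin{lemma}\label{l:L2}
For $g\in L^2(X)$ and $\tau>0$ we have $\mu\{\cV_{l,s}g>\tau\}\le C\tau^{-2}\|g\|_2^2$.
\end{lemma}

\begin{proof}
Let $\DD_j=\E_{j-1}-\E_j$. Then $g=\sum_j\DD_jg$, except that the mean of $g$ must be added if $\mu(X)<\infty$. That term plays no role, since $v_k$, $D_k$ and $D_k^*$ annihilate constants. We claim that
\begin{equation}\label{e:ao}
\|v_k\DD_jg\|_2+\|D_k\DD_jg\|_2+\|D_k^*\DD_jg\|_2\le C2^{-\gamma|k-j|}\|\DD_jg\|_2.
\end{equation}
For $j\le k$ this is Lemma \ref{l:single}(b). For $j>k$, let $Z$ be the set of points within $2^{k+4}$ of the complement of their cube of scale $j-1$. For each $x$, either $\DD_jg$ is constant on $B_k(x)$ or $B_k(x)\subset Z$. So the three functions in \eqref{e:ao} are bounded by $CM_k(\one_Z|\DD_jg|)$, and \eqref{e:bdry} gives the claim.

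Put $c_k=\sum_j2^{-\gamma|k-j|/2}\|\DD_jg\|_2$, so that $\sum_kc_k^2\le C\|g\|_2^2$. From \eqref{e:ao} we get
\[
\|v_kg\|_2\le Cc_k,\qquad\|\DD_jD_kg\|_2\le C2^{-\gamma|k-j|/2}c_k.
\]
The second bound uses the geometric mean of the two estimates for $\DD_jD_k\DD_i$. The first bound handles the last term of \eqref{e:longshort}.

Let $k$ range over $[l,s-1]$ and put $F=\sum_kD_kg$. Then $\|F\|_2^2=\sum_j\|\DD_jF\|_2^2\le C\|g\|_2^2$. For $l\le i\le s$,
\[
\overline T_sg-\overline T_ig-\E_iF=\sum_{j\le i\le k}\DD_jD_kg-\sum_{k<i<j}\DD_jD_kg.
\]
This has $L^2$ norm at most $C\sum_k2^{-\gamma|k-i|/2}c_k$. Hence its square function in $i$ has norm at most $C\|g\|_2$.

It remains to treat the martingale $a=(\E_iF)_i$. The martingale jump inequality \cite{PX,Bou} states that $\int N_\lambda(a)\dd\mu\le C\lambda^{-2}\|F\|_2^2$. With $\lambda_0=\tau J^{-1/2}/2$, the layer cake formula gives
\[
\|a\|_{[J]}\le\frac\tau2+J^{-1/2}\int_{\lambda_0}^\infty N_\lambda(a)\dd\lambda.
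\]
The last term has integral at most $C\tau^{-1}\|F\|_2^2$, and Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{l:exp}
If $|g|\le1$ and $B$ is a ball of radius $2^{s+5}$, then
\[
\mu\{x\in B:\cV_{l,s}g(x)>\tau\}\le C\exp(-c\tau)\mu(B).
\]
\end{lemma}

\begin{proof}
It suffices to prove this with a cube $I$ of scale $s$ in place of $B$. Lemma \ref{l:L2}, applied to $g\one_{B(z_I,2^{s+2})}$, gives $C'$ with $\mu\{x\in I:\cV_{l,s}g(x)>C'\}\le\mu(I)/2$. Summing Lemma \ref{l:single}(c) over $k\ge j$ shows that $\cV_{j,s}g$ varies by at most $C''$ on each cube of scale $j$.

Select the maximal cubes $I'\subset I$ with $s(I')\ge l$ on which $\cV_{s(I'),s}g>C'$ everywhere. Their total measure is at most $\mu(I)/2$. On the rest of $I$ we have $\cV_{l,s}g\le C'+C''$. On a selected cube $I'$, maximality and \eqref{e:split} give
\[
\cV_{l,s}g\le C'+C''+\cV_{l,s(I')}g.
\]
Repeating the argument inside each $I'$, we find for every $n\ge1$ that $\cV_{l,s}g\le n(C'+C'')$ on $I$ outside a set of measure $2^{-n}\mu(I)$.
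\end{proof}

\subsection{Flat scales}
Let $g$ be bounded, let $\sigma>0$, and let $m\ge0$ be an integer. Call a cube $I$ \emph{good} if
\begin{equation}\label{e:good}
|\E_Ig|\le\sigma\qquad\text{and}\qquad\E_I|g|\le2^{\gamma m/2}\sigma.
\end{equation}
We say that $g$ is \emph{$(\sigma,m)$-flat at $(x,k)$} if all cubes of scale $k-m$ that meet $B(x,2^{k+4})$ are good. On flat scales, $g$ behaves like a function bounded by $\sigma$.

\begin{lemma}\label{l:flat}
The following hold with constants independent of $g,\sigma,m$.
\begin{itemize}
\item[(a)] If $g$ is $(\sigma,m)$-flat at $(x,k)$, then $v_kg(x)\le C\sigma$.
\item[(b)] Let $l\le s$, and let $B$ be a ball of radius $2^{s+5}$. Let $W(x)$ be the maximum of $\cV_{a,s}g(x)$ over those $a\in[l,s]$ for which $g$ is $(\sigma,m)$-flat at $(x,k)$ for all $k\in[a,s]$. Put $W(x)=0$ if there is no such $a$. Then
\[
\mu\{x\in B:W(x)>\tau\sigma\}\le C\exp(-c\tau)\mu(B).
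\]
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{l:single}(a) to $\E_{k-m}g$ and Lemma \ref{l:single}(b) to $g-\E_{k-m}g$.

For (b), let $\Omega$ be the union of the good cubes of scale $s-m$ that meet $2B$. Starting from these, replace a cube by its children whenever its scale exceeds $l-m$ and all its children are good. The process ends with a partition of $\Omega$ into good cubes. Let $E_j$ be the union of the final cubes of scale $j$. Write
\[
g\one_\Omega=\tilde g+b,\qquad b=\sum_jb_j,\qquad b_j=\one_{E_j}(g-\E_jg).
\]
Then $|\tilde g|\le\sigma$, $\E_jb_j=0$, and $\E_j|b_j|\le2^{1+\gamma m/2}\sigma\one_{E_j}$.

Let $x\in B$, and let $a$ be as in the definition of $W(x)$. Flatness at $(x,s)$ gives $B_s(x)\subset\Omega$. We claim that
\begin{equation}\label{e:sep}
E_j\cap B_k(x)=\emptyset\qquad\text{for }k\in[a,s]\text{ and }j>k-m.
\end{equation}
Indeed, a final cube of such a scale $j$ has a child that is not good. That child has scale $k'-m$, where $k'=j+m-1\in[k,s]$. If the final cube met $B_k(x)$, it would lie in $B(x,2^{k+3}+2^j)\subset B(x,2^{k'+4})$. This would contradict flatness at $(x,k')$.

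For $j\le k-m$ we have $2^{\gamma m/2}\le2^{\gamma(k-j)/2}$. So \eqref{e:sep} and Lemma \ref{l:single}(b) give, for $k\in[a,s]$,
\begin{align*}
|D_kb(x)|&\le C\sigma\sum_{j\le k}2^{-\gamma(k-j)/2}M_k\one_{E_j}(x),\\
v_kb(x)&\le C\sigma\sum_{j\le k}2^{-\gamma(k-j)/2}\big(M_k\one_{E_j}(x)\big)^{1/2}.
\end{align*}
By \eqref{e:longshort} and Cauchy--Schwarz, we conclude that on $B$
\[
W\le\cV_{l,s}\tilde g+C\sigma(1+\mathcal M),\qquad
\mathcal M=\sum_j\sum_{k\ge j}2^{-\gamma(k-j)/2}M_k\one_{E_j}.
\]

Lemma \ref{l:exp} applies to $\tilde g/\sigma$. To estimate $\mathcal M$, let $q\ge2$ and $w\ge0$. The sets $E_j$ are disjoint, and $M$ has norm at most $Cq$ on $L^{q'}$. Hence
\[
\int\mathcal Mw\dd\mu\le C\int_\Omega Mw\dd\mu\le Cq\,\mu(B)^{1/q}\|w\|_{q'}.
\]
Thus $\|\mathcal M\|_q\le Cq\,\mu(B)^{1/q}$. Chebyshev's inequality, with $q$ a small multiple of $\tau$, gives the exponential bound.
\end{proof}

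\section{Proof of Proposition \ref{p:main}}\label{s:main}

Fix $f,n_0,t$ and integers $l_0\le s_0$. By monotone convergence, it suffices to find a set $E$ with $\mu(E)\le C2^{-t}\|f\|_2^2$ such that
\begin{equation}\label{e:goal}
\cV_{l_0,s_0}(e(P)f)(x)\le C(n_0+t)2^{-n_0}
\end{equation}
for all $P\in\cQ$ and all $x\notin E$ with $Mf(x)\le2^{-n_0}$. Define
\[
(\sigma_{n_0},m_{n_0})=(C_02^{-n_0},0),\qquad(\sigma_n,m_n)=(2^{-n},\lceil2n/\gamma\rceil)\quad(n>n_0).
\]
Call $P$ \emph{$n$-flat} at $(x,k)$ if $e(P)f$ is $(\sigma_n,m_n)$-flat there. By doubling, we can choose $C_0$ so that every $P$ is $n_0$-flat at every $(x,k)$ with $Mf(x)\le2^{-n_0}$. For $n>n_0$, the second condition in \eqref{e:good} is automatic because $|f|\le1$.

\subsection{Selection of phases}

\begin{lemma}\label{l:greedy}
For each $n>n_0$ there is a finite family $\mathcal A_n$ of triples $(I,Q,\beta)$, with $I$ a cube of scale in $[l_0-m_n,s_0-m_n]$, $Q\in\cQ$ and $|\beta|>2^{-n-1}$, such that
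\begin{equation}\label{e:energy}
\sum_{\mathcal A_n}|\beta|^2\mu(I)\le\|f\|_2^2,
\end{equation}
and such that for every $P\in\cQ$ and every cube $I'$ in the same range of scales,
\begin{equation}\label{e:resid}
|\E_{I'}(e(P)f)|\le2^{-n-1}+\sum_{(I,Q,\beta)\in\mathcal A_n:\ I\supset I'}|\beta|\,|\E_{I'}e(P-Q)|.
\end{equation}
\end{lemma}

\begin{proof}
Start with $g=f$, and go through the scales $j$ in decreasing order. As long as there are a cube $I$ of scale $j$ and a phase $Q\in\cQ$ for which $\beta=\E_I(e(Q)g)$ has modulus greater than $2^{-n-1}$, record $(I,Q,\beta)$ and replace $g$ by $g-\beta e(-Q)\one_I$.

Each step lowers $\|g\|_2^2$ by exactly $|\beta|^2\mu(I)$. This amount is bounded below, so the process ends and \eqref{e:energy} holds. At the moment when scale $s(I')$ is finished, we have $|\E_{I'}(e(P)g)|\le2^{-n-1}$ for all $P$, and $f=g+\sum_{I\supset I'}\beta e(-Q)$ on $I'$. This gives \eqref{e:resid}.
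\end{proof}

The function $H_n=\sum_{\mathcal A_n}|\beta|\one_I$ satisfies $\|H_n\|_1\le2^{n+1}\|f\|_2^2$. Hence
\[
E'=\bigcup_{n>n_0}\{MH_n>2^{2n+t}\}
\]
has measure at most $C2^{-t}\|f\|_2^2$.

Let $\delta_n=2^{-C_1(n+t)}$ and $\Gamma_n=\delta_n^{-C_*}$, where $C_1\ge1$ is chosen in the next lemma. To each $(I,Q,\beta)\in\mathcal A_n$ and each $L\in\cL(Q,\delta_n)$ we associate the \emph{top}
\[
(B,s,L),\qquad s=s(I)+m_n\in[l_0,s_0],\qquad B=B(z_I,2^{s+5}).
\]
Let $\mathcal T_n$ be the set of these tops.

For a point $x$, which we suppress in the notation, put
\[
d_k(P,L)=[e(P-L)]_{B(x,2^{k+5})}.
\]
Each $d_k$ satisfies the triangle inequality, since the functions involved are unimodular. Directly from the definition,
\begin{equation}\label{e:contract}
d_{k-1}\le2^{-\eta}d_k.
\end{equation}
For $n>n_0$, let $k_n(P)$ be the largest integer $k$ for which some $(B,s,L)\in\mathcal T_n$ satisfies
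\begin{equation}\label{e:capture}
x\in B,\qquad k\le s,\qquad d_k(P,L)\le\Gamma_n.
\end{equation}
Put $k_n(P)=-\infty$ if there is no such $k$, and put $k_{n_0}(P)=-\infty$.

\begin{lemma}\label{l:capture}
If $C_1$ is large enough, the following holds for all $x\notin E'$ with $Mf(x)\le2^{-n_0}$. If $P\in\cQ$, $n\ge n_0$, $k\in[l_0,s_0]$ and $k>k_n(P)$, then $P$ is $n$-flat at $(x,k)$.
\end{lemma}

\begin{proof}
The case $n=n_0$ was noted above. Let $n>n_0$, and suppose that $P$ is not $n$-flat at $(x,k)$. We find a top satisfying \eqref{e:capture}.

There is a cube $I'$ of scale $k-m_n$ that meets $B(x,2^{k+4})$ and has $|\E_{I'}(e(P)f)|>2^{-n}$. It lies in $B^*=B(x,2^{k+5})$, and $\mu(B^*)\le2^{Cn}\mu(I')$. Since $x\notin E'$,
\[
\sum_{I\supset I'}|\beta|\le\E_{I'}H_n\le2^{Cn}MH_n(x)\le2^{C(n+t)}.
\]
By \eqref{e:resid}, some $(I,Q,\beta)\in\mathcal A_n$ with $I\supset I'$ satisfies
\[
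|\E_{I'}e(P-Q)|\ge\epsilon:=2^{-C(n+t)}.
\]

Let $\theta=c\epsilon^{1/\kappa}$ and
\[
\psi(y)=\min\Big(1,\frac{\rho(y,X\setminus I')}{\theta2^{k-m_n}}\Big),
\]
with $\psi=1$ if $I'=X$. For small $c$, \eqref{e:bdry} gives $\|\one_{I'}-\psi\|_1\le\epsilon\mu(I')/2$. The function $\varphi=\theta2^{-m_n-5}\psi$ is a bump on $B^*$, and
\[
\Big|\int e(P-Q)\varphi\dd\mu\Big|\ge\theta2^{-m_n-6}\epsilon\,\mu(I')\ge\delta_n\mu(B^*)
\]
if $C_1$ is large. By \eqref{e:adm}, some $L\in\cL(Q,\delta_n)$ has $d_k(P,L)\le\Gamma_n$. The associated top $(B,s,L)$ has $s\ge s(I')+m_n=k$. Also $x\in B$, because $\rho(x,z_I)<2^{k+4}+2^{s(I)}\le2^{s+5}$.
\end{proof}

\subsection{The exceptional set}
By \eqref{e:energy}, doubling, and the bound on the length of the lists,
\begin{equation}\label{e:count}
\sum_{(B,s,L)\in\mathcal T_{n+1}}\mu(B)\le2^{C(n+t)}\|f\|_2^2\qquad(n\ge n_0).
\end{equation}
For $\mathfrak t=(B,s,L)\in\mathcal T_{n+1}$, let $W_{n,\mathfrak t}$ be the function of Lemma \ref{l:flat}(b) with $g=e(L)f$, $l=l_0$ and $(\sigma,m)=(\sigma_n,m_n)$. Thus a top of level $n+1$ is paired with flatness of level $n$. Set
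\[
E''=\bigcup_{n\ge n_0}\ \bigcup_{\mathfrak t=(B,s,L)\in\mathcal T_{n+1}}\{x\in B:W_{n,\mathfrak t}(x)>C_2(n+t)\sigma_n\}.
\]
If $C_2$ is large, then Lemma \ref{l:flat}(b) and \eqref{e:count} give
\[
\mu(E'')\le C\sum_{n\ge n_0}2^{C(n+t)}\exp(-cC_2(n+t))\|f\|_2^2\le C2^{-t}\|f\|_2^2.
\]
We take $E=E'\cup E''$.

\subsection{The pointwise estimate}
Fix $P\in\cQ$ and $x\notin E$ with $Mf(x)\le2^{-n_0}$.

\begin{lemma}\label{l:block}
Let $n\ge n_0$ and $l_0\le a\le b\le s_0$, with $k_n(P)<a$ and $b\le k_{n+1}(P)$. Then
\[
\cV_{a,b}(e(P)f)(x)\le C(n+t)2^{-n}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:contract}, there is a top $\mathfrak t=(B,s,L)\in\mathcal T_{n+1}$ with $x\in B$, $b\le s$ and $d_b(P,L)\le\Gamma_{n+1}$. Choose an integer $0\le w\le C(n+t)$ with $2^{-\eta w}\Gamma_{n+1}\le2^{-n}$. Put $a'=a+\lceil1/\eta\rceil$ and $b'=b-w$, so that
\begin{equation}\label{e:close}
d_k(P,L)\le2^{-n}2^{-\eta(b'-k)}\qquad(k\le b').
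\end{equation}
By Lemmas \ref{l:capture} and \ref{l:flat}(a), we have $v_k(e(P)f)(x)\le C2^{-n}$ for all $k\in[a,b]$. By \eqref{e:split}, the scales outside $[a',b']$ therefore contribute at most $C(n+t)2^{-n}$. It remains to estimate $\cV_{a',b'}$ when $a'\le b'$.

We claim that $k_n(L)<a'$. This is trivial for $n=n_0$. If it failed for some $n>n_0$, there would be a top $(B',s',L')\in\mathcal T_n$ with $x\in B'$, $a'\le s'$ and $d_{a'}(L,L')\le\Gamma_n$. Then \eqref{e:close} would give $d_{a'}(P,L')\le2\Gamma_n$, and \eqref{e:contract} would give $d_a(P,L')\le\Gamma_n$. This contradicts $k_n(P)<a$.

Lemma \ref{l:capture}, applied to $L$, now shows that $L$ is $n$-flat at $(x,k)$ for all $k\in[a',s]$. Since $x\in B\setminus E''$,
\[
\cV_{a',b'}(e(L)f)(x)\le\cV_{a',s}(e(L)f)(x)\le W_{n,\mathfrak t}(x)\le C(n+t)2^{-n}.
\]
Finally, let $\zeta=e(P(x)-L(x))$. On $B_k(x)$ we have $|e(P)-\zeta e(L)|\le d_k(P,L)$. By Lemma \ref{l:single}(a) and \eqref{e:close},
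\[
\cV_{a',b'}\big((e(P)-\zeta e(L))f\big)(x)\le C\sum_{k\le b'}d_k(P,L)\le C2^{-n}.
\]
Adding the last two estimates proves the lemma.
\end{proof}

Let $\tilde k_n=\max_{n_0\le i\le n}k_i(P)$, and let $N>n_0$. Split $[l_0,s_0]$ into its intersections with $(\tilde k_n,\tilde k_{n+1}]$ for $n_0\le n<N$, and with $(\tilde k_N,\infty)$. A nonempty interval $(\tilde k_n,\tilde k_{n+1}]$ lies in $(k_n(P),k_{n+1}(P)]$, so Lemma \ref{l:block} applies to it. At every scale of the last piece, $P$ is $N$-flat. Hence
\[
\cV_{l_0,s_0}(e(P)f)(x)\le C\sum_{n\ge n_0}(n+t)2^{-n}+C(s_0-l_0+1)2^{-N}.
\]
Letting $N\to\infty$ gives \eqref{e:goal}. This proves Proposition \ref{p:main}, and with it Theorem \ref{t:metric}.

\section{Specification to groups: Corollary \ref{c:groups}}\label{s:groups}

In this section constants may depend on the space, the collection and $d$. The hypotheses of Section \ref{ss:setup} persist when $\eta$ decreases, so we may check them with different exponents. Throughout, $0<\delta\le1/2$.

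\subsection{Compatible cancellative collections}
In \cite[Section 1.2]{BJT} one has $V(R)=CR^D$, which implies \eqref{e:vol}. Write $\osc_Bg=\sup_{y,y'\in B}|g(y)-g(y')|$. After division of the phases by $2\pi$, condition (4) and the cancellation condition of that paper give the hypotheses of the next lemma. Their conditions (1), (2), (3), (5) are not needed.

\begin{lemma}\label{l:BJT}
Let $\cQ$ consist of real-valued functions. Suppose there are $C'>1$ and $\varepsilon>0$ such that, for all $P,Q\in\cQ$, all balls $B$ and all bumps $\varphi$ on $B$,
\begin{gather*}
2\osc_B(P-Q)\le\osc_{C'B}(P-Q),\\
\Big|\int e(P-Q)\varphi\dd\mu\Big|\le C'\mu(B)(1+\osc_B(P-Q))^{-\varepsilon}.
\end{gather*}
Then $\cQ$ is admissible for small $\eta$, with $\cL(Q,\delta)=\{Q\}$.
\end{lemma}

\begin{proof}
Assume the left-hand side of \eqref{e:adm}, with $B$ of radius $R$. Since $\varphi/4$ is a bump on $4B$, we get $\osc_{4B}(P-Q)\le\delta^{-C}$. For $y,y'\in B$, iterate the first hypothesis on balls centered at $y$, starting from $B(y,2R)\subset4B$. This gives
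\[
|(P-Q)(y)-(P-Q)(y')|\le C(\rho(y,y')/R)^{\eta}\delta^{-C}
\]
for $\eta\le\log2/\log C'$.
\end{proof}

The conditions of \cite{BJT} are verified for homogeneous groups in Section 5 of that paper. This settles case (H). From now on we are in case (D) or (L).

\subsection{Volume of annuli}
The group $G$ is unimodular and $V$ is doubling, see \cite{Gro,VSC}. Any two points are joined by a shortest path. The second bound in \eqref{e:vol} then follows from an argument of Colding and Minicozzi \cite{CM} and Tessera \cite{Tes}, which we recall.

Let $a(h)$ be the measure of the shell $\{y:R-h\le\rho(o,y)<R+h\}$, and suppose $h>0$ and $h_0\le h\le R/5$. Take a maximal $12h$-separated subset of this shell. Move each of its points along a shortest path towards $o$, until its distance from $o$ lies in $[R-4h,R-3h]$. Each point moves by at most $5h$. The balls of radius $h$ about the new points are disjoint and lie in $B(o,R-h)\setminus B(o,R-5h)$. By doubling, $a(h)\le C(a(5h)-a(h))$. Iterating the resulting bound $a(h)\le\frac C{C+1}a(5h)$ gives \eqref{e:vol}.

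\subsection{Derivatives of polynomials}
Let $\xi\in\Sigma$. In case (D), put $h_\xi(n)=\xi^n$ for $n\in\Z$, let $\partial_\xi=\Delta_\xi$, and let $\|\cdot\|$ be the distance to the nearest integer. In case (L), put $h_\xi(n)=\exp(n\xi)$ for $n\in\R$, let $\partial_\xi Q(x)=\frac{\mathrm d}{\mathrm dn}Q(h_\xi(n)x)|_{n=0}$, and let $\|\cdot\|$ be the absolute value. In both cases $\rho(h_\xi(n)x,x)\le|n|$.

In case (L), for any $\xi$ in the Lie algebra, $n\mapsto Q(\exp(n\xi)x)$ is continuous and its differences of order $d+1$ vanish. So it is an ordinary polynomial of degree at most $d$, and $\partial_\xi Q=\sum_{l=1}^d(-1)^{l-1}l^{-1}\Delta_{\exp\xi}^lQ$. In particular $Q$ is smooth.

Thus in both cases $\partial_\xi$ lowers the degree, and on $\cQ$ we have
\begin{equation}\label{e:taylor}
\Delta_{h_\xi(n)}=\sum_{l=1}^dc_l(n)\partial_\xi^l,\qquad c_1(n)=n,\qquad|c_l(n)|\le|n|^l.
\end{equation}
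Here $c_l(n)=\binom nl$ in case (D) and $c_l(n)=n^l/l!$ in case (L). In case (D), if $q\,d!$ divides $n$, then $q$ divides each $c_l(n)=\frac nl\binom{n-1}{l-1}$.

For a word $w=(\xi_1,\dots,\xi_j)$ in $\Sigma$, write $|w|=j$ and $\partial_w=\partial_{\xi_1}\cdots\partial_{\xi_j}$.

\begin{lemma}\label{l:lip}
Let $Q\in\cQ$ and $j\ge0$, and suppose that $\|\partial_wQ(o)\|\le\Lambda R^{-|w|}$ for all $|w|>j$. Then for $|w|\ge j$ and $x,y\in B(o,R)$,
\[
\|\partial_wQ(x)-\partial_wQ(y)\|\le C\Lambda R^{-|w|-1}\rho(x,y).
\]
\end{lemma}

\begin{proof}
We have $\partial_wQ=0$ for $|w|>d$. Summing or integrating along shortest paths from $o$, we get $\|\partial_wQ\|\le C\Lambda R^{-|w|}$ on $B(o,2R)$ for all $|w|>j$, by downward induction on $|w|$. Now sum or integrate along a shortest path from $x$ to $y$, which stays in $B(o,2R)$.
\end{proof}

\subsection{An inverse theorem}
We use two classical estimates. Let $\pi$ be a real polynomial of degree at most $j$ in the variables $t_1,t_1',\dots,t_j,t_j'$, and let $a$ be the coefficient of $t_1\cdots t_j$.
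\begin{itemize}
\item If the average of $e(\pi)$ over $\{1,\dots,N\}^{2j}$ has modulus at least $\delta$, then $q'a$ is within $\delta^{-C}N^{-j}$ of an integer for some integer $1\le q'\le\delta^{-C}$. This is Weyl's inequality in inverse form, see \cite[Theorem 8.6]{GT} for the circle and equal side lengths.
\item If the average of $e(\pi)$ over $[0,N]^{2j}$ has modulus at least $\delta$, then $|a|\le\delta^{-C}N^{-j}$. This is van der Corput's lemma \cite[Proposition 2.1]{SW}.
\end{itemize}

\begin{lemma}\label{l:weyl}
Let $Q\in\cQ$, let $\varphi$ be a bump on $B=B(o,R)$, and suppose that $|\int e(Q)\varphi\dd\mu|\ge\delta\mu(B)$. Then there is an integer $1\le q\le\delta^{-C}$, equal to $1$ in case \textup{(L)}, such that
\[
\|q\,\partial_wQ(o)\|\le\delta^{-C}R^{-|w|}\qquad\text{for all }|w|\ge1.
\]
\end{lemma}

\begin{proof}
We use downward induction on $j\in\{1,\dots,d\}$. Assume that $\|q\,\partial_wQ(o)\|\le\Lambda R^{-|w|}$ for all $|w|>j$, with $1\le q,\Lambda\le\delta^{-C}$. For $j=d$ this holds with $q=\Lambda=1$. Fix $w=(\xi_1,\dots,\xi_j)$, and put $\theta=\partial_wQ(o)$ and $\epsilon=c_0\delta^{2^j}/\Lambda$ with a small constant $c_0$.

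In case (L), let $N=\epsilon R$ and $\Theta=[0,N]$. In case (D), let $N=\lfloor\epsilon R/(q\,d!)\rfloor$ and $\Theta=q\,d!\,\{1,\dots,N\}$. If $N=0$, then $R\le\delta^{-C}$ and the lemma is trivial, because $\|\cdot\|\le1$ in case (D). So we may assume $N\ge\delta^CR$.

Let $t_1,t_1',\dots,t_j,t_j'$ be independent and uniformly distributed in $\Theta$, and let $n_i=t_i-t_i'$. Write $\E$ for the expectation. If $F$ is bounded and vanishes outside $B$, then invariance of $\mu$ and Cauchy--Schwarz give
\begin{align*}
\Big|\int F\dd\mu\Big|^2&=\Big|\int\E F(h_{\xi_i}(t_i)x)\dd\mu(x)\Big|^2\\
&\le V(2R)\,\E\int F(h_{\xi_i}(n_i)x)\overline{F(x)}\dd\mu(x).
\end{align*}
The last integrand again vanishes outside $B$. Start from $F=e(Q)\varphi$ and apply this for $i=j,\dots,1$, using Jensen's inequality between the steps. We obtain
\begin{equation}\label{e:diff}
c\,\delta^{2^j}\mu(B)\le\Big|\E\int_Be\big(\Delta_{h_{\xi_1}(n_1)}\cdots\Delta_{h_{\xi_j}(n_j)}Q\big)\varphi_{\mathbf n}\dd\mu\Big|.
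\end{equation}
Here $\varphi_{\mathbf n}(x)$ is a product of $2^j$ values of $\varphi$ at points within $j\epsilon R$ of $x$. Hence $\varphi_{\mathbf n}=\varphi^{2^j}+O(\epsilon)$.

Lemma \ref{l:lip}, applied to $qQ$, shows that on $B$
\[
\|q(\partial_wQ-\theta)\|\le C\Lambda R^{-j},\qquad\|q\,\partial_{w'}Q\|\le C\Lambda R^{-|w'|}\quad(|w'|>j).
\]
Expand the phase in \eqref{e:diff} by \eqref{e:taylor}. A derivative of order $l$ has a coefficient of size at most $(\epsilon R)^l$, and in case (D) this coefficient is a multiple of $q$. So on $B$ the phase is within $C\epsilon\Lambda$ of $\theta n_1\cdots n_j$ modulo $1$. For small $c_0$ we conclude that
\[
|\E\,e(\theta n_1\cdots n_j)|\ge c\,\delta^{2^j}.
\]

In case (L), van der Corput's lemma gives $|\theta|\le\delta^{-C}R^{-j}$. In case (D), Weyl's inequality with $a=(q\,d!)^j\theta$ gives an integer $1\le q_w\le\delta^{-C}$ with $\|q_w\theta\|\le\delta^{-C}R^{-j}$, and we replace $q$ by $q\prod_{|w|=j}q_w$. There are boundedly many words, so the induction continues with a larger $\Lambda\le\delta^{-C}$.
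\end{proof}

\begin{lemma}
In cases \textup{(D)} and \textup{(L)}, the collection $\cQ$ is admissible.
\end{lemma}

\begin{proof}
The collection $\cQ$ is a group and is invariant under right translations. In case (L), translate the center of $B$ to $o$, and apply Lemma \ref{l:weyl} and then Lemma \ref{l:lip}, with $j=0$, to $P-Q$. This gives \eqref{e:adm} with $\cL(Q,\delta)=\{Q\}$.

In case (D), let $\cQ_0=\{Q\in\cQ:Q(o)=0\}$. This is a compact group under pointwise convergence. Let $\mathcal W$ be the set of words with $1\le|w|\le d$. The homomorphism
\[
\iota\colon\cQ_0\to(\R/\Z)^{\mathcal W},\qquad\iota(Q)=(\partial_wQ(o))_{w\in\mathcal W},
\]
is continuous, and it is injective by Lemma \ref{l:lip} with $\Lambda=0$. The preimage $H\subset\R^{\mathcal W}$ of $\iota(\cQ_0)$ is a closed subgroup, so it agrees with a linear subspace near the origin. Thus there is $\epsilon_0\in(0,1)$ such that $v\in H$ and $|v|_\infty<\epsilon_0$ imply $\R v\subset H$.

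Let $\Lambda=\delta^{-C}$ be the bound in Lemma \ref{l:weyl}, and let $\mathcal R$ be the set of elements of $\cQ_0$ of order at most $\Lambda$. Since $\iota$ is injective, $\mathcal R$ has at most $\Lambda^{|\mathcal W|+1}$ elements. We take $\cL(Q,\delta)=Q+\mathcal R$.

Assume the left-hand side of \eqref{e:adm}. It suffices to write $P-Q=Q_1+Q_2$ in $\cQ$, where $[e(Q_1)]_B\le C\Lambda$ and $qQ_2$ is constant for some $1\le q\le\Lambda$. Indeed, we can then take $L=Q+Q_2-Q_2(o)$. The existence of such a decomposition is unaffected by right translations and additive constants. So we may assume $B=B(o,R)$ and $P-Q\in\cQ_0$.

If $R\le\Lambda/\epsilon_0$, take $Q_2=0$. This works because distinct points have distance at least $1$. Otherwise, let $q$ be given by Lemma \ref{l:weyl}. Then $\iota(q(P-Q))$ has a representative $v\in H$ with $|v_w|\le\Lambda R^{-|w|}<\epsilon_0$. Hence $v/q$ represents $\iota(Q_1)$ for some $Q_1\in\cQ_0$. Lemma \ref{l:lip} gives $[e(Q_1)]_B\le C\Lambda$, and injectivity of $\iota$ gives $q(P-Q-Q_1)=0$.
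\end{proof}

This proves Corollary \ref{c:groups}.

\appendix

\section{Transference}\label{s:transfer}

\subsection{Proof of Theorem \ref{t:ergodic}}
We follow Calder\'on \cite{Cal}. Fix $R_0\ge1$. Let $\Phi F$ be the function inside the $L^p$ norm on the left of \eqref{e:jump} or \eqref{e:var}, formed with radii $R\le R_0$ only. Let $\Phi^Uf$ be its analogue for the action. For $R_1\ge R_0$ put
\[
F_\omega(y)=\one_{B(o,R_0+R_1)}(y)f(U^y\omega).
\]
If $x\in B(o,R_1)$ and $R\le R_0$, the substitution $y=gx$ gives
\[
T^U_R(Q,f)(U^x\omega)=T_R\big(Q(\cdot\,x^{-1}),F_\omega\big)(x).
\]
Since $\cQ$ is invariant under right translations, $\Phi^Uf(U^x\omega)=\Phi F_\omega(x)$. Let $C'$ be the constant given by Corollary \ref{c:groups}. Integrating in $x$ and $\omega$, we find
\[
V(R_1)\|\Phi^Uf\|_p^p\le\int_Y\|\Phi F_\omega\|_p^p\dd\nu(\omega)\le(C')^p\,V(R_0+R_1)\|f\|_p^p.
\]
By \eqref{e:vol}, $V(R_0+R_1)/V(R_1)\to1$ as $R_1\to\infty$. Monotone convergence in $R_0$ finishes the proof.

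\subsection{Proof of Theorem \ref{t:Z}}
For \eqref{e:hilbZ}, apply Theorem \ref{t:ergodic} with $G=\Z$ and $k(n)=c/n$. For the one-sided averages \eqref{e:avgZ}, we first work on $\Z$. Given $x$ and $P$, put $g(n)=e(P(n))f(x+n)$ and
\[
a_N=\frac1{2N+1}\sum_{|n|\le N}g(n),\qquad s_N=\sum_{0<|n|\le N}\frac{g(n)}n.
\]
Summation by parts gives
\[
\frac2N\sum_{n=1}^Ng(n)=2a_N+\frac{a_N-a_0}N+s_N-\int_0^1s_{\lfloor yN\rfloor}\dd y.
\]
The second term on the right has $\ell^2$ norm at most $C\|a\|_{[1]}$, and $N\mapsto\lfloor yN\rfloor$ is nondecreasing. So the seminorm $\|\cdot\|_{[J]}$ of the left-hand side is at most
\[
2\|a\|_{[J]}+C\|a\|_{[1]}+2\|s\|_{[J]}.
\]
Hence \eqref{e:CJ} holds for one-sided averages on $\Z$. The argument of Section \ref{ss:deduce} gives \eqref{e:jump} and \eqref{e:var} for them, and the transference above applies unchanged. Finally, a sequence of finite $r$-variation converges. Intersecting the resulting sets of full measure over all $d$ gives the last assertion of the theorem.

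\end{document}
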